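\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\g}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title{Loewner Driving Functions of $p$-Weil--Petersson Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
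By a theorem of Wang, a Jordan curve is a Weil--Petersson quasicircle exactly when its Loewner driving function has finite Dirichlet energy. We extend this equivalence from the exponent $2$ to every exponent $0<p<\infty$. The driving function lies in the Besov space $\dot B^{1/2+1/p}_{p,p}(\R)$ if and only if the log-derivatives of the uniformizing maps lie in the analytic Besov space $B_p$, and the two norms are comparable on bounded sets.

It follows that the Loewner transform is a homeomorphism between the $p$-integrable Teichm\"uller space and a real Besov space. The same estimates show that, on the whole H\"older--Zygmund scale above $C^1$, a curve has exactly half a derivative more than its driving function. This settles a conjecture stated by Rohde and Wang.
\end{abstract}

\section{Introduction}

\subsection*{Background on driving functions}

In this paper a \emph{loop} is an oriented Jordan curve $\g$ through $\infty$, rooted at $\infty$. There are two classical ways to encode it. Loewner's equation gives a real \emph{driving function} $W$. The Riemann mapping theorem gives conformal maps $f_+$ and $f_-$, fixing $\infty$, from the upper and lower half-planes $\HH_+=\HH$ and $\HH_-$ onto the left and right sides of $\g$. Wang found an exact relation between the two. We write $z=x+iy$, and $dz^2$ for area measure.

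\begin{theorem}[{\cite[Theorems 1.2 and 1.4]{Wang}}]\label{thm:wang}
The Loewner energy $\frac12\int W'(t)^2\,dt$ of a loop is finite if and only if the loop is a Weil--Petersson quasicircle. In that case
\[
\frac12\int_\R W'(t)^2\,dt=\frac1\pi\sum_\pm\int_{\HH_\pm}|(\log f_\pm')'|^2\,dz^2 .
\]
\end{theorem}

Many further descriptions of this energy and of this class of curves are now known; see \cite{Bishop,FVW,Martino,MartinoWang} and the survey \cite{WangSurvey}. The Weil--Petersson class is the member $p=2$ of the scale of $p$-integrable Teichm\"uller spaces. For $p\ge1$ these have been characterized by dilatations, by conformal maps and by weldings \cite{Guo,WM,MW,Matsuzaki}. To our knowledge, their driving functions had not been identified for any $p\ne2$. The proof of Theorem~\ref{thm:wang} rests on an orthogonality relation for the Dirichlet inner product, which is specific to $p=2$.

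\subsection*{Relation to Besov norms of the log-derivative}

Fix $0<p<\infty$. Let $P_j$, $j\in\mathbb Z$, be the smooth Littlewood--Paley projections to frequencies $|\xi|\asymp2^j$. For a continuous $W:\R\to\R$ with $W(t)=o(|t|)$ at infinity, put
\[
I_p(W)=\sum_{j\in\mathbb Z}2^{j(1+p/2)}\|P_jW\|_{L^p}^p .
\]
For any other driving function put $I_p(W)=\infty$. Thus $I_p^{1/p}$ is the quasinorm of $\dot B^{1/2+1/p}_{p,p}(\R)$. In particular
\[
I_2(W)\asymp\int W'(t)^2\,dt,\qquad I_p(W)\asymp\iint\frac{|W(s)-W(t)|^p}{|s-t|^{2+p/2}}\,ds\,dt\quad(p>2).
\]
On the side of the curve, let $n$ be the least integer with $np>1$, so that $n=1$ when $p>1$. Put
\[
J_p^\pm(\g)=\int_{\HH_\pm}\big|(\log f_\pm')^{(n)}\big|^p\,|y|^{np-2}\,dz^2,\qquad J_p=J_p^++J_p^- .
\]
These integrals define the analytic Besov space $B_p$.

\begin{thm}\label{thm:main}
Let $0<p<\infty$ and let $\g$ be a loop with driving function $W$. Then
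\[
I_p(W)<\infty\quad\Longleftrightarrow\quad J_p(\g)<\infty .
\]
More precisely:
\begin{enumerate}[(i)]
\item If $\min(I_p(W),J_p(\g))\le B<\infty$, then $\g$ is a $K$-quasicircle with $K=K(p,B)$.
\item If $\g$ is a $K$-quasicircle, then $C^{-1}I_p(W)\le J_p^\pm(\g)\le C\,I_p(W)$ for each sign, with $C=C(p,K)$.
\item If $p\neq2$, the constant $C$ cannot be chosen independently of $K$.
\end{enumerate}
\end{thm}

The range of $p$ is the largest possible. The value $p=\infty$ corresponds to H\"older-$1/2$ functions. Quasislits have such driving functions \cite{MR}, but such functions need not generate simple curves \cite{Lind}. Part (iii) shows that an exact identity between Besov norms, as in Theorem~\ref{thm:wang}, can hold only for $p=2$. Chords in $\C\setminus\R_+$ are covered by taking $W=0$ on $\R_-$.

\subsection*{Relation to the integrable Teichm\"uller spaces}

Let $\mathcal B_p=\{W: W(0)=0,\ I_p(W)<\infty\}$. Let $\mathcal T_p$ be the set of quasicircles that pass through $0,1,\infty$ in this order and satisfy $J_p^+<\infty$. We normalize $f_+$ to fix $0$ and $1$, and give $\mathcal T_p$ the topology of convergence of $\log f_+'$ in $B_p$. For $p\ge1$ this is the $p$-integrable Teichm\"uller space \cite{MW}, whose elements are called $p$-Weil--Petersson curves.

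\begin{thm}\label{thm:homeo}
Let $0<p<\infty$. Every $W\in\mathcal B_p$ drives a unique loop with $\g(0)=0$ and $\g(1)=1$, and $W\mapsto\g$ is a homeomorphism from $\mathcal B_p$ onto $\mathcal T_p$. Moreover, for a Jordan curve on the sphere, the finiteness of $I_p(W)$ depends neither on the root nor on the orientation.
\end{thm}

\subsection*{Relation to H\"older regularity}

Let $\Lambda^s$ denote the H\"older--Zygmund class, which equals $C^s$ when $s$ is not an integer. Wong \cite{Wong} and Lind and Tran \cite{LT} showed that $C^\alpha$ driving functions generate $C^{\alpha+1/2}$ curves for $\alpha>1/2$, with a correction when $\alpha+1/2$ is an integer. Rohde and Wang \cite{RW} stated the converse as a conjecture. They proved it for $\alpha\le3/2$, with logarithmic corrections at $\alpha=1$ and $\alpha=3/2$. For higher orders, the best converse we know of is due to Earle and Epstein \cite{EE}: $C^k$ curves have $C^{k-1}$ driving functions. We obtain the exact correspondence at every order.

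\begin{thm}\label{thm:holder}
Let $\g$ be a loop, or a simple chord in $(\HH,0,\infty)$, parametrized by capacity. Let $U$ be an open interval of times and let $\beta>1$. The following are equivalent.
\begin{enumerate}[(i)]
\item $W\in\Lambda^{\beta-1/2}_{\rm loc}(U)$.
\item $\g\in\Lambda^\beta_{\rm loc}(U)$ and $\g'\ne0$ on $U$.
\item The arc $\g(U)$ locally has some $\Lambda^\beta$ parametrization with nonvanishing derivative.
\end{enumerate}
\end{thm}

All three theorems come from one pair of pointwise estimates. Following Dyn'kin \cite{Dyn93,Dyn97}, we measure the smoothness of $W$ by the size of $\db W$ for an extension of $W$ to $\C$. We measure that of $\g$ by the dilatation $\mu$ of a quasiconformal parametrization. In one direction, we solve Loewner's equation along vertical segments in complex time. This extends the capacity parametrization to the plane, and its dilatation is essentially an Abel integral of $\db W$. In the other direction, we define the capacity and the driving function of a slit whose tip has been moved off the curve. Complexification was used for real-analytic data in \cite{LT}, and quasiconformal variation of the tip goes back to \cite{EE}. What is new is that both constructions are carried out for rough data, with linear bounds between $\db W$ and $\mu$.

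Section~\ref{sec:prelim} collects the tools. The two estimates are proved in Sections~\ref{sec:forward} and~\ref{sec:converse}, and Section~\ref{sec:conformal} compares $\mu$ with $\log f_\pm'$. The three theorems are deduced in Sections~\ref{sec:conclusion} to~\ref{sec:holder}. Section~\ref{sec:informal} describes a question that we leave open.

\section{Preliminaries and notation}\label{sec:prelim}

A \emph{quasiconformal map} is a quasiconformal homeomorphism of $\C$ unless a domain is named. Its dilatation is $\mu_F=\db F/\partial F$, and we write $\mu^\#(z)=\overline{\mu(\bar z)}$. A $K$-quasicircle is the image of $\R$ under a $K$-quasiconformal map. We use the standard theory of conformal and quasiconformal maps freely \cite{AIM,LV,Pom}.

\subsection*{The Loewner flow of a loop}

Following \cite{RW,Wang}, a loop is parametrized by capacity as follows. Let $D_t=\C\setminus\g(-\infty,t]$. There are conformal maps $\psi_t:D_t\to\HH$, sending $\g(t)$ to $0$ and $\infty$ to $\infty$, such that
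\[
\psi_t\circ\psi_0^{-1}(w)=w-W(t)+2t/w+O(w^{-2}).
\]
When expansions of this form are composed, the constant terms add, and so do the coefficients of $1/w$. The maps $\varphi_t(w)=\psi_t^{-1}(w-W(t))$ satisfy Loewner's equation
\begin{equation}\label{eq:pde}
\partial_t\varphi_t(w)=-2\varphi_t'(w)/(w-W(t)).
\end{equation}
A change of the origin and unit of time replaces $W$ by $\rho^{-1}(W(a+\rho^2\,\cdot)-W(a))$. Together with affine maps of the plane, we call this \emph{rescaling}.

If two loops have the same driving function, the maps $\tilde\varphi_t\circ\varphi_t^{-1}$ patch together to an automorphism of $\C$. So $W$ determines the loop up to an affine map. For $W=0$ we may take $\g(t)=t$ and $\varphi_t(w)=t-w^2/4$.

\subsection*{Gauges}

The \emph{Whitney squares} over a dyadic interval $I$ are $I\times[|I|,2|I|]$ and its mirror image in $\R$. A \emph{gauge} is a measurable function $m\ge0$ on $\C\setminus\R$. We write $m(Q)$ for its essential supremum on a Whitney square $Q$, and $[m]_p^p=\sum_Qm(Q)^p$. For $A\ge4$ and $a>0$, set
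\[
M_Am(z)=A\esssup_{|w-x|<A|y|}\ \min\Big(1,\Big|\frac{\Im w}{y}\Big|\Big)^{1/A}m(w),\qquad
S_am(z)=\sum_{k\ge0}2^{-ka}m(x+2^kiy).
\]
The quantity $A^{-1}M_Am$ increases with $A$. Enlarging $A$ absorbs constant factors, and also displacements of $z$ by a bounded hyperbolic distance. Since $|y|^{-b/A}$ is locally integrable for $A>b$, we have
\begin{equation}\label{eq:Lb}
\|m\|_{L^b(B(0,R))}\le M_Am(i)\qquad\text{for }A\ge A(b,R).
\end{equation}

\begin{lem}\label{lem:gauge}
The following operators are bounded for $[\,\cdot\,]_p$: the operator $M_A$; the operator $S_a$, if $ap>1$; and $m\mapsto m\circ\Psi$, if $\Psi$ is $K$-quasiconformal and $\Psi(\R)=\R$. The last bound depends only on $p$ and $K$.
\end{lem}

\begin{proof}
Let $\ell,\ell'$ denote the sides of $Q,Q'$. We have $M_Am(Q)^p\le C\sum(\ell'/\ell)^{p/A}m(Q')^p$, summed over the squares $Q'$ within distance $C\ell$ of $Q$. Each $Q'$ occurs only for $\ell\ge\ell'/C$, and for boundedly many $Q$ of each side. This gives the first claim. The second holds because $[m(x+2^kiy)]_p^p\le2^k[m]_p^p$. For the third, $\Psi$ and $\Psi^{-1}$ map each Whitney square into a bounded number of Whitney squares.
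\end{proof}

An extension of $W$ to $\C$, still denoted by $W$, is \emph{$L$-admissible} if it is continuous, smooth off $\R$, and satisfies $|\nabla^kW|\le L|y|^{1/2-k}$ for $k=1,2$. Such an extension is H\"older-$1/2$ on $\C$. We define two gauges:
\[
\nu(z)=|y|^{1/2}|\db W(z)|,\qquad \omega(z)=2^{j/2}|P_jW(x)|\quad\text{for }2^{-j}\le|y|<2^{1-j}.
\]
Admissibility and $\nu$ are invariant under rescaling. The next lemma is a form of Dyn'kin's description of Besov spaces \cite{Dyn93}. We prove it in Appendix~\ref{app}.

\begin{lem}\label{lem:besov}
Let $W:\R\to\R$ be continuous, with $W(t)=o(|t|)$.
\begin{enumerate}[(a)]
\item We have $[\omega]_p^p\asymp I_p(W)$, and the H\"older-$1/2$ constant of $W$ is at most $CI_p(W)^{1/p}$.
\item If $W$ has H\"older-$1/2$ constant $L$, it has a $CL$-admissible extension, linear in $W$, with $[\nu]_p^p\le CI_p(W)$. If also $W\in\Lambda^s(\R)$, this extension has $\nu=O(|y|^{s-1/2})$.
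\item There is a monotone sublinear operator $\mathcal K$, bounded for $[\,\cdot\,]_p$, such that $\omega\le\mathcal K\nu$ for every admissible extension.
\end{enumerate}
\end{lem}

\subsection*{Three lemmas on quasiconformal maps}

\begin{lem}[Stability]\label{lem:stab}
Let $G_1,G_2$ be $K$-quasiconformal maps whose dilatations $\mu_1,\mu_2$ agree outside $B(0,R)$. Assume that $G_1(0)=0$, that $1/R\le|G_1(1)|\le R$, and that $G_2\circ G_1^{-1}(w)=w+w_0+o(1)$ at $\infty$. Then, for some $b=b(K)<\infty$,
\[
\sup_\C|G_2-G_1-w_0|\le C(K,R)\,\|\mu_1-\mu_2\|_{L^b}.
\]
\end{lem}

\begin{proof}
The map $H=G_2\circ G_1^{-1}-w_0$ is the principal solution for a Beltrami coefficient $\lambda$ supported in $B(0,C)$, and $|\lambda\circ G_1|\le C|\mu_1-\mu_2|$. For some $s=s(K)>2$, the Neumann series gives $\|\db H\|_{L^s}\le C\|\lambda\|_{L^s}$. Since $H(w)-w$ is the Cauchy transform of $\db H$, we get $|H(w)-w|\le C\|\lambda\|_{L^s}$. The Jacobian of $G_1$ is bounded in $L^{1+\eps(K)}(B(0,R))$. A change of variables and H\"older's inequality finish the proof.
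\end{proof}

Let $F$ be $K$-quasiconformal and $\g=F(\R)$. Define the time change $T$ by $F(x)=\g(T(x))$, with $T(0)=0$, and put $V=W\circ T$. For $\tau\in\C$ let
\[
q_\tau(\zeta)=\tau-\zeta^2,\qquad \iota_\tau(\zeta)=\zeta\sqrt{1+\tau/\zeta^2}\quad(|\zeta|^2>|\tau|),
\]
so that $q_\tau\circ\iota_{\tau-\tau'}=q_{\tau'}$. For real $x$, the map $G_x=\psi_{T(x)}\circ F\circ q_x$ sends $\HH$ onto itself. It extends by reflection to a $K$-quasiconformal map fixing $0$, and
\begin{equation}\label{eq:real}
G_x\circ\iota_x\circ G_0^{-1}(w)=w-V(x)+2T(x)/w+O(w^{-2}).
\end{equation}

\begin{lem}[Compactness]\label{lem:compact}
\leavevmode
\begin{enumerate}[(a)]
\item The map $T$ is a quasisymmetric homeomorphism of $\R$, the function $W$ is H\"older-$1/2$, and $T(x+r)-T(x)\asymp G_x(\sqrt r)^2$ for $r>0$. All constants depend only on $K$.
\item Let $F_k\to F$ locally uniformly, where all maps are $K$-quasiconformal, and choose units of time so that $T_k(1)=T(1)=1$. Then $T_k\to T$, $W_k\to W$ and $\varphi_{k,t}(w)\to\varphi_t(w)$, locally uniformly in all variables.
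\end{enumerate}
\end{lem}

\begin{proof}
In the setting of (b), let $x_k\to x$. The maps $G_{k,x_k}/G_{k,x_k}(1)$ form a normal family. For any limit $G$, the map $F\circ q_x\circ G^{-1}$ is conformal in $\HH$, so $G=G_x/G_x(1)$. Comparing Laurent coefficients in \eqref{eq:real}, we find that
\[
G_{k,x_k}(1)/G_{k,0}(1),\qquad V_k(x_k)/G_{k,0}(1),\qquad T_k(x_k)/G_{k,0}(1)^2
\]
converge to the corresponding quantities for $F$. Taking $x_k=1$ gives $G_{k,0}(1)\to G_0(1)$. Hence $T_k$, $V_k$ and $G_{k,x}$ converge locally uniformly.

In particular, with $T(1)=1$, the numbers $T(-1)<0$, $V(1)$ and $G_0(1)>0$ are continuous functions on the compact set of $K$-quasiconformal maps fixing $0$ and $1$. Applying the resulting bounds to all rescalings of $F$ gives (a). The rest of (b) follows from $W=V\circ T^{-1}$ and $\psi_{T(x)}^{-1}=F\circ q_x\circ G_x^{-1}$.
\end{proof}

By (a), the capacity parametrization $F\circ T^{-1}$ has a $K'(K)$-quasiconformal extension.

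Now let $\Gamma$ be the restriction to $\R$ of a $K$-quasiconformal map. For $z\notin\R$ and any map $\Phi$, write
\[
\Phi^z(w)=\frac{\Phi(x+|y|w)-\Gamma(x)}{\Gamma(x+|y|)-\Gamma(x)} .
\]

\begin{lem}[Gluing]\label{lem:glue}
There are $\eps>0$ and $K'$, depending only on $K$, with the following property. Let $\mathcal G\subset\C\setminus\R$, and let $F_1$ be a $C^1$ map on $\bigcup_{z\in\mathcal G}B(z,|y|/2)$. Assume that for every $z\in\mathcal G$,
\[
\sup_{[-1/\eps,1/\eps]}|\Gamma^z-\mathrm{id}|\le\eps,\qquad \|F_1^z-\mathrm{id}\|_{C^1(B(iy/|y|,1/2))}\le\eps .
\]
Then $\Gamma$ has a $K'$-quasiconformal extension that is $C^1$ off $\R$ and equals $F_1$ near $\mathcal G$.
\end{lem}

\begin{proof}
Let $\mathcal E$ be the Beurling--Ahlfors extension, normalized so that $\mathcal E(\mathrm{id})=\mathrm{id}$. Put $F_0=f_\pm\circ\mathcal E(f_\pm^{-1}\circ\Gamma)$ on $\HH_\pm$. This is a quasiconformal extension of $\Gamma$, with constant depending only on $K$. It is a $C^1$ diffeomorphism off $\R$, and the construction commutes with rescaling.

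Suppose that $\Gamma_k\to\mathrm{id}$ locally uniformly, with $K$ fixed. The normalized maps $f_{k,\pm}$ have uniformly quasiconformal extensions, so they tend to the identity locally uniformly in the closed half-planes. The formula for $\mathcal E$ then gives $F_{0,k}\to\mathrm{id}$ in $C^1_{\rm loc}(\C\setminus\R)$. So for small $\eps$ and $z\in\mathcal G$, the map $F_0^z$ is as $C^1$-close to the identity on $B(iy/|y|,1/2)$ as we wish.

Choose a smooth cutoff $\chi$ with $|\nabla\chi|\le C/|y|$, equal to $1$ on the discs $B(z,|y|/8)$, $z\in\mathcal G$, and supported in the union of the discs $B(z,|y|/4)$. Put $F=\chi F_1+(1-\chi)F_0$. On each of the latter discs, $F$ is $C^1$-close to the identity after rescaling. Elsewhere $F=F_0$. Hence $F$ is a local diffeomorphism off $\R$ with bounded distortion, and $F_0^{-1}\circ F$ moves points of $\HH_\pm$ by a bounded hyperbolic distance. This last map is therefore proper, so it is a diffeomorphism of $\HH_\pm$, and it extends by the identity to $\R$. Since lines are removable, $F$ is quasiconformal.
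\end{proof}

\section{The Loewner equation in complex time}\label{sec:forward}

\begin{prop}\label{prop:forward}
Let $\g$ be a $K$-quasicircle parametrized by capacity, and fix an $L$-admissible extension of its driving function. Then $\g$ has a $K'$-quasiconformal extension $F$, of class $C^1$ off $\R$, such that
\[
|\mu_F|\le M_A\nu .
\]
Wherever $M_A\nu(z)\le1$, we also have $|\partial F(z)|\le2|\g(x+|y|)-\g(x)|/|y|$. Here $A$ and $K'$ depend only on $K$ and $L$.
\end{prop}

The point $\g(t)$ is the one whose Loewner trajectory hits the singularity at time $t$. We use the same rule at a complex time $\tau=x+iy$, reached along the real axis up to $x$ and then vertically.

\begin{proof}
\emph{Step 1: the vertical equation.} For $\tau=x+iy\notin\R$ and $0\le r\le1$, put
\[
\sigma=x+iy(1-r^2),\qquad c=2i\sqrt{iy},\qquad e_\tau(r)=\frac{W(\tau)-W(\sigma)}{cr},\qquad e_\tau(0)=0 .
\]
The root is the principal one, so $c^2=-4iy$ and $\arg c\in\{\pi/4,3\pi/4\}$. Direct estimates and admissibility give
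\begin{equation}\label{eq:e}
\|e_\tau\|_\infty\le\frac{|y|^{1/2}}2\int_0^1\frac{|\nabla W(x+isy)|}{\sqrt{1-s}}\,ds,\qquad
|\nabla_\tau e_\tau(r)|\le\frac{CL}{|y|\sqrt{1-r}} .
\end{equation}
For the second bound, use $\nabla^2W$ when $r\le1/2$ and $\nabla W$ when $r\ge1/2$. So $\tau\mapsto e_\tau$ is continuous into $C[0,1]$ and of class $C^1$ into $L^1[0,1]$.

Consider the equation
\begin{equation}\label{eq:v}
v(r)=e(r)+\frac{U(r)}r,\qquad U(r)=\int_0^r\frac{d\rho}{v(\rho)},
\end{equation}
for $v\in C[0,1]$. When $e=0$ it has the solution $v=1$. The linearization there is $h\mapsto h+\frac1r\int_0^rh$, with bounded inverse $h\mapsto h-r^{-2}\int_0^r\rho h(\rho)\,d\rho$. By the inverse function theorem, for $\|e\|_\infty<\eps_0$ there is a solution depending continuously on $e$, with $\|v-1\|_\infty\le1/10$. Subtracting the equations for two solutions and integrating gives
\begin{equation}\label{eq:diff}
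\tilde U(r)-U(r)=-\int_0^r\frac{\tilde e-e}{v\tilde v}(\rho)\,\exp\Big(-\int_\rho^r\frac{ds}{s\,v(s)\tilde v(s)}\Big)\,d\rho .
\end{equation}
Here $|1/(v\tilde v)|\le2$ and $\Re\,(1/(v\tilde v))\ge1/2$.

Take $e=e_\tau$, for $\tau$ in the open set where $\|e_\tau\|_\infty<\eps_0$. By \eqref{eq:diff}, the gradient $\nabla_\tau U$ exists, is continuous in $(\tau,r)$ for $0\le r\le1$, and satisfies
\begin{equation}\label{eq:gradU}
|\nabla_\tau U|\le2\|\nabla_\tau e_\tau\|_{L^1}.
\end{equation}
By \eqref{eq:v}, $\partial_rU=1/v$ is $C^1$ for $0<r<1$, so mixed derivatives commute there. Put
\[
g=W(\tau)+cU,\qquad Z=g-W(\sigma)=crv .
\]
Since $\sigma_r=c^2r/2$, we have $\partial_rg=2\sigma_r/Z$. This is Loewner's equation along $\sigma$, started at the singularity. At $r=1$ we have $g=W(x)+cv(1)\in\HH$, so we can define the $C^1$ map
\[
F_1(\tau)=\varphi_x(g(\tau,1)).
\]

\emph{Step 2: a formula for $\db F_1$.} Let
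\[
E=\db_\tau g-2\,\db_\tau\sigma/Z .
\]
Since $\db_\tau\sigma=r^2/2$, the function $E$ is bounded as $r\to0$. By \eqref{eq:pde},
\[
\db F_1(\tau)=\varphi_x'(g(\tau,1))\,E(\tau,1).
\]
From $\partial_rg=2\sigma_r/Z$ we get
\[
\partial_rE=-\frac2{Z^2}\big(\sigma_r\,\db_\tau Z-\db_\tau\sigma\,\partial_rZ\big).
\]
Substitute $Z=g-W(\sigma)$ in the bracket. The terms containing $\partial W$ cancel. Since $\bar\sigma_r=-\sigma_r$ and $\db_\tau(\sigma+\bar\sigma)=1$, what remains is $\sigma_r\big(E-(\db W)(\sigma)\big)$. Thus
\[
\partial_rE=\frac{(\db W)(\sigma)-E}{rv^2}.
\]
This linear equation has only one solution that is bounded at $r=0$, and therefore
\[
E(\tau,1)=\int_0^1\frac{(\db W)(\sigma)}{rv^2}\exp\Big(-\int_r^1\frac{ds}{s\,v(s)^2}\Big)\,dr .
\]
The exponential has modulus at most $r^{1/2}$, and $|(\db W)(\sigma)|\le|y|^{-1/2}(1-r^2)^{-3/4}M_4\nu(\tau)$. Hence
\begin{equation}\label{eq:dbF}
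|\db F_1(\tau)|\le C\,|y|^{-1/2}\,|\varphi_x'(g(\tau,1))|\,M_4\nu(\tau).
\end{equation}

\emph{Step 3: gluing.} Let $\mathcal G=\{M_A\nu\le1\}$. We claim that if $A$ is large in terms of $K$ and $L$, then Lemma~\ref{lem:glue} applies to $\g$, $F_1$ and $\mathcal G$. We also claim that, once a point $z\in\mathcal G$ is rescaled to $\pm i$ with $\g(0)=0$ and $\g(1)=1$, we have
\begin{equation}\label{eq:flat}
|\varphi_0'(g(z,1))|\le2,\qquad 1/2\le|\partial F_1(z)|\le2 .
\end{equation}
The construction commutes with rescaling. So it is enough to examine a sequence of normalized data $(\g_k,W_k)$ with $M_k\nu_k(\pm i)\le1$.

For such a sequence, $\nu_k\to0$ locally uniformly off $\R$. Any limit of the $W_k$ is H\"older-$1/2$ on $\C$ and holomorphic off $\R$. It is therefore entire, and constant by Liouville's theorem. So $W_k\to0$ locally uniformly in $\C$, and $\nabla W_k\to0$ locally uniformly off $\R$. By Lemma~\ref{lem:compact}(b), every limit of the $\g_k$ is parametrized by capacity and driven by $0$. Thus $\g_k\to\mathrm{id}$ and $\varphi_{k,t}(w)\to t-w^2/4$. By \eqref{eq:pde}, the latter convergence holds in $C^1_{\rm loc}$.

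By \eqref{eq:e} and dominated convergence, $\|e_\tau\|_\infty$ and $\|\nabla_\tau e_\tau\|_{L^1}$ tend to $0$ locally uniformly in $\tau$. With \eqref{eq:gradU}, this shows that $g(\tau,1)\to c$ and $F_1(\tau)\to x-c^2/4=\tau$ in $C^1_{\rm loc}(\C\setminus\R)$. Both claims follow.

Let $F$ be the map given by Lemma~\ref{lem:glue}. On $\mathcal G$, the bounds \eqref{eq:dbF} and \eqref{eq:flat} give the estimate on $\partial F$, and $|\mu_F|\le CM_4\nu\le M_A\nu$ for large $A$. Off $\mathcal G$ we have $|\mu_F|<1<M_A\nu$.
\end{proof}

\section{The driving function at complex parameters}\label{sec:converse}

\begin{prop}\label{prop:converse}
Let $F$ be $K$-quasiconformal with dilatation $\mu$. Let $W$ be the driving function of $F(\R)$, let $T$ be the time change, and let $\Psi$ be the Beurling--Ahlfors extension of $T^{-1}$ to both half-planes. Then $W$ has an $L$-admissible extension with
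\[
\nu\le(M_A|\mu|)\circ\Psi ,
\]
where $L$ and $A$ depend only on $K$.
\end{prop}

We first extend \eqref{eq:real} to complex $x$. For $\tau\in\C$, consider the slit $\Sigma_\tau=(-\infty,\Re\tau]\cup[\Re\tau,\tau]$. The preimage of $\C\setminus\Sigma_\tau$ under $q_\tau$ has two components. The \emph{upper sheet} is the one that contains $is$ for large $s>0$, and the other is the \emph{lower sheet}.

Let $\lambda$ be a Beltrami coefficient with $|\lambda|\le|\mu|$ that equals $\mu$ outside a compact set. Define $\kappa_{\lambda,\tau}$ as the pull-back under $q_\tau$ of $\lambda$ on the upper sheet, and of $\lambda^\#$ on the lower sheet. Let $G_{\lambda,\tau}$ be a quasiconformal map with dilatation $\kappa_{\lambda,\tau}$ that fixes $0$. Near $\infty$, the map $\iota_\tau$ pulls $\kappa_{\lambda,\tau}$ back to the dilatation of $G_0$. So we can normalize $G_{\lambda,\tau}$, and define $V_\lambda(\tau)$ and $T_\lambda(\tau)$, by
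\begin{equation}\label{eq:complex}
G_{\lambda,\tau}\circ\iota_\tau\circ G_0^{-1}(w)=w-V_\lambda(\tau)+2T_\lambda(\tau)/w+O(w^{-2}).
\end{equation}
By \eqref{eq:real}, $V_\mu=V$ and $T_\mu=T$ on $\R$. Under rescaling, $V_\lambda$ and $T_\lambda$ transform as $V$ and $T$ do.

\begin{lem}\label{lem:holo}
If $\lambda=0$ on a disc $B$ centered on $\R$, then $V_\lambda$ and $T_\lambda$ are holomorphic in $B$.
\end{lem}

\begin{proof}
Fix $\tau_0\in B$ and $\eps>0$ with $B(\tau_0,10\eps^2)\subset B$. Let $\chi$ be smooth, equal to $0$ on $B(0,\eps)$ and to $1$ outside $B(0,2\eps)$. For $\tau$ near $\tau_0$, the map $h_\tau(\zeta)=\zeta+\chi(\zeta)(\iota_{\tau-\tau_0}(\zeta)-\zeta)$ is a diffeomorphism of $\C$ whose dilatation depends holomorphically on $\tau$.

The slits $\Sigma_\tau$ and $\Sigma_{\tau_0}$ agree outside $B$, and $\C\setminus(B\cup\Sigma_\tau)$ is connected. So $h_\tau$ respects the two sheets over $\C\setminus B$. Over $B$, both Beltrami coefficients vanish. Hence $G_{\lambda,\tau}\circ h_\tau$ has dilatation $\kappa_{\lambda,\tau_0}$ outside $B(0,2\eps)$, and $\mu_{h_\tau}$ inside.

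It follows that $G_{\lambda,\tau}\circ h_\tau\circ G_{\lambda,\tau_0}^{-1}$ has a compactly supported dilatation that is holomorphic in $\tau$. This map fixes $0$ and is $w+O(1)$ at $\infty$. By the Ahlfors--Bers theorem it is holomorphic in $\tau$. So are its Laurent coefficients $V_\lambda(\tau_0)-V_\lambda(\tau)$ and $2T_\lambda(\tau)-2T_\lambda(\tau_0)$.
\end{proof}

\begin{lem}\label{lem:lip}
Assume $T(1)=1$. Let $\lambda,\lambda'$ be as above and equal to $\mu$ outside $B(0,300)$. Then for $|\tau|\le100$,
\[
|T_\lambda(\tau)|+|V_\lambda(\tau)|\le C,\qquad |T_\lambda(\tau)-T_{\lambda'}(\tau)|+|V_\lambda(\tau)-V_{\lambda'}(\tau)|\le M_{A_0}|\mu|(i),
\]
where $C$ and $A_0$ depend only on $K$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:compact}(a), $G_0(1)\asymp1$. So the map \eqref{eq:complex} is univalent and zero-free on $\{|w|>C\}$. The coefficient and growth bounds for such maps give the first estimate. Together with quasisymmetry, they also give $|G_{\lambda,\tau}(1)|\asymp1$.

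The map $H=G_{\lambda',\tau}\circ G_{\lambda,\tau}^{-1}$ fixes $0$. Its expansion is $w-\delta V+2\,\delta T/w+\cdots$, where $\delta V$ and $\delta T$ are the two differences to be estimated. Lemma~\ref{lem:stab} gives
\[
\sup_w|H(w)-w+\delta V|\le C\|\kappa_{\lambda,\tau}-\kappa_{\lambda',\tau}\|_{L^b}\le C\|\mu\|_{L^{3b}(B(0,300))}.
\]
The second inequality holds because the Jacobian $1/(4|z-\tau|)$ of $q_\tau^{-1}$ is locally in $L^{3/2}$. Taking $w=0$ bounds $\delta V$, and integrating over a large circle bounds $\delta T$. We conclude by \eqref{eq:Lb}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:converse}]
For a dyadic interval $I=[t_I,t_I+|I|]$, write $T^{-1}(I)=[x_I,x_I+\rho_I]$ and $z_I=x_I+i\rho_I$. Let $\lambda_I$ be $0$ on $B_I=B(x_I,100\rho_I)$ and $\mu$ elsewhere. By Lemma~\ref{lem:holo}, the functions $T_I=T_{\lambda_I}$ and $V_I=V_{\lambda_I}$ are holomorphic in $B_I$. Call $I$ \emph{good} if $M_A|\mu|(z_I)\le1$. Whenever we work with one interval $I$, we rescale so that $x_I=t_I=0$ and $\rho_I=|I|=1$.

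If $A\ge A_0$ is large in terms of $K$, then every good $I$ satisfies
\begin{equation}\label{eq:good}
|T-\mathrm{id}|\le1/10\ \text{ on }[-90,90],\qquad |T_I-\mathrm{id}|\le1/10\ \text{ on }B(0,90).
\end{equation}
To see this, take a sequence with $M_k|\mu_k|(i)\le1$. Then $\mu_k\to0$ almost everywhere, so the normalized maps $F_k$ tend to the identity. By Lemma~\ref{lem:compact}(b), $T_k\to\mathrm{id}$. By Lemma~\ref{lem:lip}, the functions $T_{I,k}$ are bounded on $B(0,100)$, and $|T_{I,k}-T_k|\le A_0/k$ on its real diameter. Vitali's theorem gives $T_{I,k}\to\mathrm{id}$ locally uniformly in $B(0,100)$. This proves \eqref{eq:good}.

For good $I$, it follows that $|T_I'-1|\le1/100$ on $B(0,80)$. So $T_I$ is bi-Lipschitz on this disc, and its image contains $B(0,70)$. Put $W_I=V_I\circ T_I^{-1}$. If $I$ is not good, let $W_I$ be the constant $W(t_I)$. In both cases $W_I$ is holomorphic in $B(t_I,10|I|)$, and there
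\begin{equation}\label{eq:WI}
|W_I-W(t_I)|\le C|I|^{1/2}.
\end{equation}
Take a smooth partition of unity $(\theta_I)$ on $\C\setminus\R$, where $\theta_I$ is supported within distance $|I|/10$ of the Whitney squares over $I$ and $|\nabla^k\theta_I|\le C|I|^{-k}$ for $k=1,2$. Extend $W$ by $\sum_I\theta_IW_I$. By \eqref{eq:WI} and the H\"older bound of Lemma~\ref{lem:compact}(a), this extension is $L(K)$-admissible. On the squares over $I$,
\[
\db W=\sum_{I'}(W_{I'}-W_I)\,\db\theta_{I'} .
\]
Only intervals $I'$ that meet $I$ and satisfy $|I'|/|I|\in\{1/2,1,2\}$ contribute.

Let $z$ lie in a square over $I$ and in the support of $\theta_{I'}$. Suppose first that $I$ and $I'$ are both good, and put $\tau=T_{I'}^{-1}(z)$ and $\delta=M_{A_0}|\mu|(z_I)$. By \eqref{eq:good} for $I$ and for $I'$, we have $|\tau|\le10$ and $B_{I'}\subset B(0,300)$. Lemma~\ref{lem:lip} gives $|T_I(\tau)-z|\le\delta$, and hence $|\tau-T_I^{-1}(z)|\le2\delta$. Since $V_I'$ is bounded on $B(0,80)$,
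\[
|W_I(z)-W_{I'}(z)|\le|V_I(T_I^{-1}(z))-V_I(\tau)|+|V_I(\tau)-V_{I'}(\tau)|\le C\delta .
\]
If one of $I,I'$ is not good, then \eqref{eq:WI} gives $|W_I(z)-W_{I'}(z)|\le C$, while $M_A|\mu|>1$ at $z_I$ or at $z_{I'}$.

In all cases $\nu(z)\le C\max_{I'}M_A|\mu|(z_{I'})$, where $I'$ runs over $I$ and its neighbours. The points $z_{I'}$ are at bounded hyperbolic distance from $\Psi(z)$ or from its conjugate. Enlarging $A$ completes the proof.
\end{proof}

\section{The log-derivative of the uniformizing map}\label{sec:conformal}

The estimates of this section are variants of those in \cite{Dyn97}. We give proofs because we need all $p>0$. We treat $f=f_+$; the case of $f_-$ is identical.

Put $a_l=y^l|(\log f')^{(l)}|$ on $\HH$ and $a_l=0$ on $\HH_-$. By Koebe's theorem, $a_l\le C_l$. By subharmonicity, $J_p^+\asymp[a_n]_p^p$. For $1\le l<n$, repeated integration along a vertical line from infinity gives $a_l(z)\le y^l\int_y^\infty a_n(x+is)s^{-l-1}\,ds$. So, for every loop and $1\le l\le n$,
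\begin{equation}\label{eq:al}
a_l\le S_lM_4a_n,\qquad [a_l]_s^s\le C[a_n]_s^s\le CJ_p^+\quad\text{whenever } s\ge p\text{ and } ls>1 .
\end{equation}
The constants here depend only on $p$ and $s$.

\begin{prop}\label{prop:conformal}
Let $\g$ be a $K$-quasicircle. The following hold with $A$ and $K'$ depending only on $K$ and $n$.
\begin{enumerate}[(a)]
\item Every $K$-quasiconformal extension $F$ of $f$ satisfies $a_n\le S_nM_A|\mu_F|$.
\item Some $K'$-quasiconformal extension $F$ of $f$ satisfies $|\mu_F|\le M_Am$, where $m=\sum_{l=1}^na_l^{n/l}$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) By rescaling, it suffices to estimate $a_n(i)$. Let $F_0=F$. For $k\ge1$, let $F_k$ have dilatation $0$ on $B(0,2^{k+1})$ and $\mu_F$ elsewhere. Each $F_k$ is conformal in $B(i,2^k)$, so $d_k=(\log F_k')^{(n)}(i)$ is $O(2^{-kn})$.

Rescale $B(i,2^k)$ to the unit disc, and normalize $F_k$ and $F_{k+1}$ as in Lemma~\ref{lem:stab}, with $w_0=0$. Then $|F_k'(0)|\asymp1$. By that lemma and \eqref{eq:Lb}, the two maps differ by at most $\delta_k=M_A|\mu_F|(2^ki)$. If $\delta_k$ is small, Cauchy's estimates give
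\[
|d_k-d_{k+1}|\le C2^{-kn}\delta_k .
\]
Otherwise the same bound follows from $d_k=O(2^{-kn})$. Now sum over $k$.

(b) For $z\in\HH_-$ put $F_1(z)=\sum_{l=0}^nf^{(l)}(\bar z)(z-\bar z)^l/l!$. Then
\[
\db F_1(z)=f^{(n+1)}(\bar z)(z-\bar z)^n/n!\,.
\]
The function $y^n|f^{(n+1)}/f'|$ is bounded by a sum of products $a_{l_1}\cdots a_{l_j}$ with $l_1+\dots+l_j=n$. So it is at most $Cm$.

Consider a sequence of maps $f_k$ that fix $0$ and $1$ and satisfy $M_km_k(-i)\le1$. Then $f_k''/f_k'\to0$ in $\HH$, and the $f_k$ have uniformly quasiconformal extensions. Hence $f_k\to\mathrm{id}$ locally uniformly in $\HH\cup\R$, and $F_1\to\mathrm{id}$ in $C^1_{\rm loc}(\HH_-)$. Therefore, for large $A$, Lemma~\ref{lem:glue} applies to $\Gamma=f|_\R$ and $\mathcal G=\{z\in\HH_-:M_Am(z)\le1\}$, and $|\mu_{F_1}(z)|\le Cm(\bar z)$ on $\mathcal G$. Use the glued map in $\HH_-$ and $f$ in $\HH$. Off $\mathcal G$ the required bound is trivial.
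\end{proof}

\section{Conclusion of the proof of Theorem~\ref{thm:main}}\label{sec:conclusion}

It remains to show that a bound on either energy forces the loop to be a quasicircle. We use the following result.

\begin{theorem}[\cite{MR,Lind}]\label{thm:lind}
A driving function on $[0,t]$ with H\"older-$1/2$ constant less than $4$ generates a simple curve that lies in $\HH$ at positive times.
\end{theorem}

The cone estimate in the next proof adapts an argument of \cite{RTZ}. For loops of finite Loewner energy, the quasicircle bound is \cite[Proposition 2.9]{RW}.

\begin{lem}\label{lem:pieces}
Let $W(0)=0$. Suppose that $\R$ is the union of $N$ closed intervals, on each of which $|W(s)-W(t)|\le|s-t|^{1/2}$. Then $W$ drives a $K(N)$-quasicircle.
\end{lem}

\begin{proof}
For $s<t$, let $\phi_{s,t}:\HH\to\HH$ be the inverse of the centered Loewner map driven by $W-W(s)$ on $[s,t]$. By Theorem~\ref{thm:lind} and concatenation, its image is $\HH$ minus a simple curve with tip $\phi_{s,t}(0)$.

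Fix $t$ and $y>0$, and write $Z_u=X_u+iY_u=\phi_{t-u,t}(iy)$. Then $dZ_u=-2\,du/Z_u-d_uW(t-u)$, so $(Y^2)'=4Y^2/(X^2+Y^2)$. The drift of $X$ points towards $0$. Hence $|X_u|\le|X_{u_0}|+\sqrt{u-u_0}$ as long as $t-u$ and $t-u_0$ lie in the same one of the $N$ intervals.

Suppose that $X_{u_0}^2\le bY_{u_0}^2$, and put $\theta=1/(2b+1)$. We claim that $Y_u^2\ge Y_{u_0}^2+\theta(u-u_0)$ on this interval. Whenever this inequality holds, we have $X_u^2\le(2b+2/\theta)Y_u^2$, and so $(Y^2)'\ge4\theta/3>\theta$. This proves the claim, and gives $X_u^2\le(6b+2)Y_u^2$ on the interval. Starting from $b=0$ and iterating at most $N$ times, we find
\begin{equation}\label{eq:cone}
|X_u|\le CY_u,\qquad y^2+u/C\le Y_u^2\le y^2+4u\qquad(u\ge0),
\end{equation}
with $C=C(N)$. These bounds persist as $y\to0$. We also have
\begin{equation}\label{eq:crad}
\partial_u\log\big(Y_u/|\phi_{t-u,t}'(iy)|\big)=4Y_u^2/|Z_u|^4\asymp Y_u^{-2}.
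\end{equation}

Glue copies of $\HH$, indexed by $t$, along the maps $\phi_{s,t}$. Their increasing union is a noncompact simply connected Riemann surface. The integral of \eqref{eq:crad} over $u>0$ diverges, so at a fixed point the hyperbolic metrics of the copies tend to $0$. The surface is therefore $\C$. We obtain conformal maps $\psi_t:D_t\to\HH$ with $\psi_s\circ\psi_t^{-1}=\phi_{s,t}$ and $\bigcup_tD_t=\C$. The formula $\g(t)=\psi_s^{-1}(\phi_{s,t}(0))$, for any $s<t$, defines a simple curve. It satisfies $D_t=\C\setminus\g(-\infty,t]$, and $\g(t)\to\infty$ as $t\to-\infty$.

We claim that
\begin{equation}\label{eq:qs}
\diam\g[t-h,t+h]\le C\,|\g(t\pm h)-\g(t)| .
\end{equation}
Rescale so that $t=0$, $h=1$ and $|(\psi_{-2}^{-1})'(i)|=1$. By \eqref{eq:cone}, the set $\psi_{-2}(\g[-1,1])$ lies in a fixed compact subset of $\HH$. Koebe's theorem then gives $\diam\g[-1,1]\le C$. It also shows that, for $j\in\{0,1\}$, the conformal radius of $D_{-2}$ at $\g(j)$ is at least $1/C$. By the computation in \eqref{eq:crad}, the logarithm of the conformal radius of $D_s$ at $\g(j)$ decreases at a rate at most $4(\Im\psi_s(\g(j)))^{-2}$. By \eqref{eq:cone}, this rate is bounded for $s\le j-1$. Hence $|\g(j)-\g(j-1)|\ge1/C$, which proves \eqref{eq:qs}.

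By \eqref{eq:qs}, $\g(t)\to\infty$ as $t\to+\infty$ as well, and $\g$ satisfies Ahlfors' three-point condition. Finally, $\psi_t(\g(s))\to\infty$ as $s\to\infty$ by \eqref{eq:cone}. So $\psi_t$ fixes $\infty$, and $\g$ is driven by $W$.
\end{proof}

\begin{lem}\label{lem:Iqc}
If $W(0)=0$ and $I_p(W)\le B$, then $W$ drives a $K(p,B)$-quasicircle.
\end{lem}

\begin{proof}
In this proof constants depend on $p$ and $B$. Call $[s,t]$ \emph{steep} if $|W(t)-W(s)|>\sqrt{t-s}$. By Lemma~\ref{lem:besov}(a), $W$ is H\"older-$1/2$. So
\[
W(t)-W(s)=\sum_j\big(P_jW(t)-P_jW(s)\big),
\]
and the $j$th term is at most $C\min(2^{-j/2},2^{j/2}(t-s))$. For large $C_1$, the terms with $2^j(t-s)\notin[1/C_1,C_1]$ contribute at most $\frac12\sqrt{t-s}$. Hence, above one endpoint of a steep interval, there is a Whitney square $Q$ of side $\asymp t-s$ with $\omega(Q)\ge1/C$.

There are boundedly many squares with $\omega(Q)\ge1/C$, and each serves boundedly many disjoint intervals. So any family of disjoint steep intervals has at most $N(p,B)$ members. Consequently some set of $N$ points meets every steep interval: for finite subfamilies use the greedy choice of right endpoints, and then pass to a limit. Lemma~\ref{lem:pieces} applies to the closures of the complementary intervals.
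\end{proof}

\begin{lem}\label{lem:Jqc}
If $J_p(\g)\le B$, then $\g$ is a $K(p,B)$-quasicircle.
\end{lem}

\begin{proof}
By \eqref{eq:al} with $l=1$ and $s=np$, we have $a_1\le1/2$ outside a bounded number of Whitney squares. Hence $|f'(x+is)|\le C(y/s)^{1/2}|f'(x+iy)|$ for $0<s<y$. Integrating and using Koebe's theorem, we see that $\diam f[a,b]$ is at most a constant times the Euclidean length of the hyperbolic geodesic from $f(a)$ to $f(b)$. By the Gehring--Hayman theorem \cite[Section 4.6]{Pom}, this length is at most an absolute constant times the length of any crosscut with the same endpoints. The same holds for $f_-$.

Let $z_1,z_2,z_3$ lie on $\g$ in this order. If $z_2$ is not on the segment $[z_1,z_3]$, then this segment contains a crosscut of one side of $\g$ with one endpoint before $z_2$ and one after it. So in every case $|z_2-z_1|\le C|z_3-z_1|$, which is Ahlfors' condition.
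\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (i) follows from Lemmas~\ref{lem:Iqc} and~\ref{lem:Jqc}, since $W$ determines the loop.

For (ii), let $\g$ be a $K$-quasicircle. Its driving function is H\"older-$1/2$ by Lemma~\ref{lem:compact}(a). Take the extension from Lemma~\ref{lem:besov}(b), and the map $F$ from Proposition~\ref{prop:forward}. Extend $\Psi=F^{-1}\circ f_+$ from $\HH$ to $\C$ by reflection. Then $\tilde F=F\circ\Psi$ is a quasiconformal extension of $f_+$. With Proposition~\ref{prop:conformal}(a), we have
\begin{equation}\label{eq:chain1}
|\mu_F|\le M_A\nu,\qquad |\mu_{\tilde F}|\le C(|\mu_F|+|\mu_F^\#|)\circ\Psi,\qquad a_n\le S_nM_A|\mu_{\tilde F}| .
\end{equation}
Since $np>1$, Lemma~\ref{lem:gauge} gives $J_p^+\le C[\nu]_p^p\le CI_p$.

Conversely, take $F$ from Proposition~\ref{prop:conformal}(b) and the extension of $W$ from Proposition~\ref{prop:converse}. With Lemma~\ref{lem:besov}(c), we have
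\begin{equation}\label{eq:chain2}
|\mu_F|\le M_Am,\qquad \nu\le(M_A|\mu_F|)\circ\Psi,\qquad \omega\le\mathcal K\nu ,
\end{equation}
where $\Psi$ now extends $T^{-1}$. By \eqref{eq:al} with $s=np/l$, we have $[m]_p^p\le CJ_p^+$. Hence $I_p\le C[\omega]_p^p\le CJ_p^+$. The proof for $J_p^-$ is the same. Parts (i) and (ii) together give the stated equivalence.

For (iii), take $W=\rho W_0$, where $W_0\ne0$ is smooth, compactly supported and vanishes at $0$. By Lemma~\ref{lem:Iqc} it drives a quasicircle. We have $I_p(W)\asymp\rho^p$, while $J_2\asymp\rho^2$ by Theorem~\ref{thm:wang}. By \eqref{eq:al}, every loop satisfies $J_p\le C_pJ_2$ if $p>2$, and $J_2\le C_pJ_p$ if $p<2$. So as $\rho\to\infty$, the ratio $J_p/I_p$ tends to $0$ if $p>2$ and to $\infty$ if $p<2$.
\end{proof}

\section{The $p$-Weil--Petersson class of loops}\label{sec:homeo}

Call a sequence of gauges \emph{tight} if it is bounded for $[\,\cdot\,]_p$ and the sums $\sum_Qm_k(Q)^p$ have uniformly small tails. A tight sequence that tends to $0$ on each Whitney square tends to $0$ for $[\,\cdot\,]_p$.

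Up to an error of arbitrarily small norm, a tight sequence is dominated by a fixed bounded gauge supported on finitely many squares. So tightness is preserved by bounded monotone sublinear operators. It is also preserved by composition with uniformly quasiconformal maps that preserve $\R$ and fix $0$ and $1$.

\begin{proof}[Proof of Theorem~\ref{thm:homeo}]
A quasicircle through $0,1,\infty$ has exactly one capacity parametrization with $\g(0)=0$ and $\g(1)=1$. So Lemma~\ref{lem:Iqc} and Theorem~\ref{thm:main} show that $W\mapsto\g$ is a bijection from $\mathcal B_p$ onto $\mathcal T_p$.

Suppose that $W_k\to W$ in $\mathcal B_p$. By Lemma~\ref{lem:besov}(a) the convergence is locally uniform, and by Lemma~\ref{lem:Iqc} the loops $\g_k$ are $K$-quasicircles for a single $K$. By Lemma~\ref{lem:compact}(b), every limit of the $\g_k$ is driven by $W$. So $\g_k\to\g$, and the normalized conformal maps satisfy $f_k\to f$ locally uniformly. The extension in Lemma~\ref{lem:besov}(b) is linear, so $[\nu_k-\nu]_p\to0$ and $(\nu_k)$ is tight. By \eqref{eq:chain1}, the gauges $a_n$ of the $f_k$ form a tight sequence. Hence $y^n|(\log f_k'-\log f')^{(n)}|$ is tight and tends to $0$ on each square. Thus $\g_k\to\g$ in $\mathcal T_p$.

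Conversely, suppose that $\g_k\to\g$ in $\mathcal T_p$. By subharmonicity, vertical integration and Cauchy's estimates, $y^l|(\log f_k'-\log f')^{(l)}|\to0$ uniformly on $\HH$ for every $l\ge1$. So the Schwarzian derivatives converge in the Bers norm. Since the Bers embedding is a homeomorphism onto its image, the $f_k$ have uniformly quasiconformal extensions. By Lemma~\ref{lem:compact}, $W_k\to W$ locally uniformly, with a common H\"older-$1/2$ bound. Hence $P_j(W_k-W)\to0$ locally uniformly for each $j$.

The gauges $a_n$ of the $f_k$ are tight for the exponent $p$, and so for each exponent $np/l$. By \eqref{eq:al}, the gauges $m$ of Proposition~\ref{prop:conformal}(b) are tight. By \eqref{eq:chain2}, so is $(\omega_k)$. It follows that $I_p(W_k-W)\to0$.

Finally, by Lemma~\ref{lem:Iqc}, Propositions~\ref{prop:forward} and~\ref{prop:converse}, and Lemma~\ref{lem:besov}, we have $I_p(W)<\infty$ if and only if $\g=F(\R)$ for a quasiconformal $F$ with $[\,|\mu_F|\,]_p<\infty$. To change the root or the orientation, we postcompose $F$ with a M\"obius map and precompose it with a M\"obius map preserving $\R\cup\{\infty\}$. The first leaves $\mu_F$ unchanged. The second is a hyperbolic isometry of $\C\setminus\R$, so it changes $[\,|\mu_F|\,]_p$ by a bounded factor.
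\end{proof}

\section{H\"older--Zygmund regularity}\label{sec:holder}

We need two more classical results.

\begin{theorem}[Dyn'kin \cite{Dyn93}]\label{thm:dynkin}
Let $s>0$. A function $u$ is of class $\Lambda^s$ near a point of $\R$ if and only if it has a continuous extension to a complex neighbourhood of that point, of class $C^1$ off $\R$, with $\db u=O(|y|^{s-1})$. If $s>1$, the extension can be chosen $C^1$ in the whole neighbourhood.
\end{theorem}

\begin{theorem}[{Teichm\"uller--Wittich estimate, see \cite[Section V.6]{LV}}]\label{thm:TW}
Let $G$ be $K$-quasiconformal, with $G(0)=0$ and $\int_{|z|<1}|\mu_G|\,|z|^{-2}\,dz^2\le B$. Then $|G(z)|\asymp|z|\,|G(1)|$ for $|z|\le1$, with constants depending only on $K$ and $B$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:holder}]
Fix $t_0\in U$. For a chord, $\psi_s$ denotes the usual centered mapping-out function. The implication (ii)$\Rightarrow$(iii) is trivial.

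(i)$\Rightarrow$(ii). Multiply $W-W(t_0)$ by a smooth cutoff at a small scale around $t_0$. Since $\beta-1/2>1/2$, the result lies in $\Lambda^{\beta-1/2}(\R)$ and has H\"older-$1/2$ constant at most $1$. By Lemma~\ref{lem:pieces} it drives a quasicircle $\tilde\g$. For $s$ slightly less than $t_0$, we have $\g=\psi_s^{-1}\circ\tilde\psi_s\circ\tilde\g$ near $t_0$. The map $\psi_s^{-1}\circ\tilde\psi_s$ is conformal near $\tilde\g(t_0)$, so we may assume $\g=\tilde\g$.

By Lemma~\ref{lem:besov}(b), $\nu=O(|y|^{\beta-1})$, and then also $M_A\nu=O(|y|^{\beta-1})$. So the extension $F$ from Proposition~\ref{prop:forward} has $\mu_F=O(|y|^{\beta-1})$. By Theorem~\ref{thm:TW}, $\g$ is bi-Lipschitz near $t_0$. The last assertion of Proposition~\ref{prop:forward} now shows that $\partial F$ is bounded near $t_0$. Hence $\db F=O(|y|^{\beta-1})$, and Theorem~\ref{thm:dynkin} gives (ii).

(iii)$\Rightarrow$(i). Take a regular $\Lambda^\beta$ parametrization that respects the orientation and sends $0$ to $\g(t_0)$. By Theorem~\ref{thm:dynkin}, it extends to a quasiconformal $C^1$ embedding $F_*$ of a small disc $B(0,10r^2)$, with dilatation $O(|y|^{\beta-1})$. For small $r$, the image meets the curve only along the image of the real diameter, and it lies in $\HH$ if $\g$ is a chord.

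We first reduce to a quasicircle. Put $a=-r^2$ and define $s$ by $\g(s)=F_*(a)$. The map $G=\psi_s\circ F_*\circ q_a$ is defined on $\HH\cap B(0,3r)$, and reflects to a quasiconformal embedding of $B(0,3r)$. Its restriction to $B(0,2r)$ extends to a quasiconformal map of $\C$ that commutes with conjugation, which we still call $G$. Let $F$ be a quasiconformal map with the same dilatation as $G\circ q_a^{-1}:\C\setminus(-\infty,a]\to\HH$. For the quasicircle $F(\R)$ and a suitable unit of time, the map $G_a$ equals $G$. So the arc $F[a,a+4r^2]$ of $F(\R)$ and the arc $F_*[a,a+4r^2]$ of $\g$ have the same driving function, up to translations in time and space. Moreover $\mu_F=\mu_{F_*}$ near $0$. We may therefore assume $\g=F(\R)$.

For $x$ near $0$, the dilatation of $G_x$ is $O(|\zeta|^{2\beta-2})$, uniformly in $x$. By Theorem~\ref{thm:TW} and Lemma~\ref{lem:compact}(a), $T$ is bi-Lipschitz near $0$. So the map $\Psi$ in Proposition~\ref{prop:converse} satisfies $|\Im\Psi|\asymp|y|$ near $T(0)$. That proposition gives $\nu=O(|y|^{\beta-1})$ there, that is, $\db W=O(|y|^{\beta-3/2})$. Theorem~\ref{thm:dynkin} gives (i).
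\end{proof}

\section{An informal discussion}\label{sec:informal}

Our constants come from compactness arguments, and we have not determined how they grow with $K$. The example in the proof of Theorem~\ref{thm:main}(iii) suggests that the curve responds to small oscillations of $W$ with the power $p$, and to large ones with the power $2$. It is therefore natural to ask whether every loop satisfies
\[
J_p(\g)\asymp\sum_Q\Phi_p(\omega(Q)),\qquad \Phi_p(s)=\begin{cases}s^p,&s\le1,\\ s^2,&s\ge1,\end{cases}
\]
with constants depending only on $p$. Theorem~\ref{thm:main} gives this on bounded sets, and Theorem~\ref{thm:wang} gives it for $p=2$. We do not prove it in general.

\appendix
\section{Extensions of Besov functions}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:besov}]
The function $W_j=P_jW$ is entire of exponential type $O(2^j)$. The Plancherel--P\'olya inequality, valid for all $p>0$, states that
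\begin{equation}\label{eq:PP}
\sum_{k\in\mathbb Z}\ \sup_{|2^jz-k|\le10}|W_j(z)|^p\le C2^j\|W_j\|_{L^p}^p .
\end{equation}

(a) The bound $[\omega]_p^p\le CI_p$ follows from \eqref{eq:PP}, and the reverse bound is immediate. In particular $\|W_j\|_\infty\le C2^{-j/2}I_p^{1/p}$. If $I_p<\infty$, Bernstein's inequality shows that $\sum_j(W_j-W_j(0))$ converges to a function with H\"older-$1/2$ constant at most $CI_p^{1/p}$. This function differs from $W$ by a polynomial, which is constant because $W(t)=o(|t|)$.

(b) Let $\chi$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put
\[
W(z)=W(0)+\sum_j\big(\chi(2^jy)W_j(z)-W_j(0)\big).
\]
On the strip $|y|\le2^{1-j}$ we have $|W_j^{(k)}|\le CL2^{j(k-1/2)}$ for $k=0,1,2$. Summing these bounds shows that the extension is $CL$-admissible. We have
\[
\db W=\frac i2\sum_j2^j\chi'(2^jy)W_j ,
\]
and only terms with $1\le2^j|y|\le2$ are nonzero. So \eqref{eq:PP} gives $[\nu]_p^p\le CI_p$. If $W\in\Lambda^s(\R)$, then $W_j=O(2^{-js})$ on the same strip, and $\nu=O(|y|^{s-1/2})$.

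(c) Write $W_j(x)=\int W(t)\,2^jk(2^j(t-x))\,dt$, and split $k=k_++k_-$ according to the sign of the frequency. Each $k_\pm$ is entire, and is $O((1+|z|)^{-N})$ in $\HH_\pm$ for every $N$. Stokes' formula in the two half-planes gives
\[
|W_j(x)|\le C_N2^j\int_\C\frac{|\db W(w)|}{(1+2^j|w-x|)^N}\,dw^2 .
\]
Hence, with $\ell,\ell'$ the sides of $Q,Q'$,
\[
\omega(Q)\le\mathcal K\nu(Q):=\sum_{Q'}\mathcal K(Q,Q')\,\nu(Q'),\qquad \mathcal K(Q,Q')=C_N\Big(\frac{\ell'}\ell\Big)^{3/2}\Big(\frac{\ell}{\diam(Q\cup Q')}\Big)^N .
\]
Put $p_0=\min(p,1)$ and take $N>3/2+1/p_0$. Summing first over the squares of a given side, we see that $\sum_{Q'}\mathcal K(Q,Q')$ and $\sum_Q\mathcal K(Q,Q')^{p_0}$ are uniformly bounded. By the subadditivity of $s\mapsto s^p$ when $p\le1$, and by Jensen's inequality when $p>1$,
\[
\mathcal K\nu(Q)^p\le C\sum_{Q'}\mathcal K(Q,Q')^{p_0}\,\nu(Q')^p .
\]
Summing over $Q$ shows that $\mathcal K$ is bounded.
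\end{proof}

\end{document}
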